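# The Weinstein–Moser theorem for Morse–Bott minima

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a Hamiltonian have a Morse–Bott minimum along a closed symplectic submanifold $M$ of codimension $2r$. We prove that every sufficiently low energy level carries at least $r+\mathrm{CL}(M)$ geometrically distinct periodic orbits, and at least $r\cdot\mathrm{SB}(M)$ if the orbits are nondegenerate. No topological or resonance condition is imposed. This proves the generalized Weinstein–Moser conjecture with the multiplicities predicted by Ginzburg and Kerman. The theorem extends to every non-coisotropic minimum. In particular, a magnetic field of maximal rank $2r$ on a closed manifold has at least $r$ contractible closed orbits at every low energy.

## 1. Introduction

Let $(P,\omega)$ be a symplectic manifold. Let $K$ be a smooth function with a Morse–Bott nondegenerate minimum, of value $0$, along a closed connected submanifold $M$ of dimension $m$. We replace $P$ by a small tubular neighbourhood of $M$.

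At $x\in M$ the nonzero eigenvalues of the linearized Hamiltonian vector field are $\pm2\pi i\,a_j(x)$, with frequencies $a_1(x)\ge\dots\ge a_{r(x)}(x)>0$. Here $2r(x)$ is the rank of $\omega$ on $(T_xM)^\omega$. Put
$$r=\max_x r(x),\qquad M^\circ=\{x: r(x)=r\},\qquad h=a_1+\dots+a_r,$$
where $a_j(x)=0$ for $j>r(x)$. We assume $r\ge1$, that is, $M$ is not coisotropic. If $M$ is symplectic, then $M^\circ=M$, $2r=\operatorname{codim}M$, and $h$ is smooth.

Cohomology is rational unless stated otherwise. Let $\mathrm{CL}(M;M^\circ)$ be the largest number of positive-degree classes in $H^*(M)$ whose product is nonzero on $M^\circ$. Write $\mathrm{CL}(M)=\mathrm{CL}(M;M)$ and $\mathrm{SB}(M)=\dim H^*(M)$. Orbits are counted geometrically, so iterates are not new orbits. A periodic orbit is *nondegenerate* if its linearized return map in the energy level does not have the eigenvalue $1$.

### Previous results

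If $M$ is a point, Weinstein [We73] and Moser [Mo] proved that every low level carries $r$ periodic orbits. The *generalized Weinstein–Moser conjecture* [Ke, GK02, Gi05] concerns symplectic $M$. It predicts a periodic orbit on every low level and, in its strong form [GK02, §1], at least $r+\mathrm{CL}(M)$ of them. It grew out of the work of Arnold [Ar] and Ginzburg [Gi87] on magnetic flows on surfaces. The best results known to me are the following.

* **One orbit, $M$ symplectic.** Ginzburg and Gürel [GG] proved existence on every low level if $c_1(TP)=\lambda[\omega]$ with $\lambda\neq0$, or if $c_1(TP)=0$ and $M$ is spherically rational. Usher [Us] proved it whenever $c_1(TP)|_M$ is torsion. Without such hypotheses, existence was known on almost every low level [Lu].
* **One orbit, magnetic flows.** Assenza, Benedetti and Macarini [ABM] recently proved existence at every low energy for every nonzero magnetic field, improving on [Sc, As].
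* **Multiplicity.** Kerman [Ke] obtained $r+q\,\mathrm{CL}(M)$ orbits under global resonance conditions. These require each relation $a_i=ka_j$, $k\in\mathbb N$, to hold everywhere or nowhere on $M$, and $q$ is the number of resonance classes. He suggested that the true bound is $r(\mathrm{CL}(M)+1)$.
* **Nondegenerate multiplicity.** When $a_1=\dots=a_r$, Ginzburg and Kerman [GK99] obtained a bound of about half the total Betti number of the energy level. They conjectured the bound $r\cdot\mathrm{SB}(M)$ in that case.

### New results

**Theorem A.** *Fix an integer $b\le\dim H^*(M^\circ)$. There are $e_0,T_0>0$ such that for every $e\in(0,e_0)$:*

1. *The level $\{K=e\}$ carries at least $r+\mathrm{CL}(M;M^\circ)$ periodic orbits of period at most $T_0$.*
2. *If all periodic orbits of period at most $T_0$ on this level, iterates included, are nondegenerate, then there are at least $rb$ geometrically distinct ones.*

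These orbits have diameter $O(\sqrt e)$, so they are contractible.

**Corollary B (generalized Weinstein–Moser conjecture).** *If $M$ is symplectic of codimension $2r$, every sufficiently low level carries at least $r+\mathrm{CL}(M)$ contractible periodic orbits, and at least $r\cdot\mathrm{SB}(M)$ in the nondegenerate case.*

For the kinetic energy on $(T^*M,\omega_{\rm can}+\pi^*\sigma)$ one has $2r(x)=\operatorname{rank}\sigma_x$. This gives:

**Corollary C.** *Let $\sigma\not\equiv0$ be a closed $2$-form on a closed connected Riemannian manifold $M$. At every sufficiently low energy the magnetic flow has at least $\frac12\max_x\operatorname{rank}\sigma_x$ contractible periodic orbits. If $\sigma$ has constant rank $2r$, it has at least $r+\mathrm{CL}(M)$, and at least $r\cdot\mathrm{SB}(M)$ in the nondegenerate case.*

When the frequencies vary, more is true.

**Theorem D.** *Let $M$ be symplectic.*

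1. *If $h$ has finitely many critical points, every sufficiently low level carries at least $r(\mathrm{CL}(M)+1)$ periodic orbits, of uniformly bounded period.*
2. *If some global maximum point of $h$ fails to be a local maximum of some $a_j$, then the number of periodic orbits on $\{K=e\}$ tends to infinity as $e\to0$.*

**Sharpness.** On $\mathbb{CP}^k\times\mathbb C^r$ take $K=H(z)/g(x)$, where $H=\sum\beta_j|z_j|^2$ and $g=\sum\lambda_i|x_i|^2/|x|^2$ have generic positive coefficients. On $\{K=e\}$ the flow is a reparametrization of the linear torus flow of $H-eg$. For all but countably many $e$ it has exactly $r(k+1)$ periodic orbits, all nondegenerate. So A(2) and D(1) are sharp, and this example attains A(1) when $r=1$ or $k=0$.

We do not prove Kerman's bound without the hypothesis on $h$. We also do not decide when an individual level has infinitely many orbits.

### Method

Section 2 reduces the search for orbits of bounded period to a function on a finite-dimensional sphere bundle over $M$. It combines variational reduction as in [We78], small loops as in [GK02], and Clarke's dual variable [Cl].

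The main difficulty is to distinguish new orbits from iterates when frequencies cross and resonate. Suppose that the number of orbits stays bounded along a sequence of low levels. Localization for $\mathbb Z/p$ then bounds the local cohomology of the limiting function at infinitely many periods (Section 4). The limiting function has an extra torus symmetry, which rotates each Fourier mode separately. Localization for this torus shows that such a bound can hold only if the frequencies can be rounded to a discrete set without changing cohomology (Section 5). After rounding, we compute the cohomology of a short window of periods explicitly (Section 6).

For related uses of Smith theory see [Sh, CGG]. The choice of window is in the spirit of the common index jump of [LZ].

## 2. Finite-dimensional reduction

We use the convention $\omega(\cdot,X_K)=dK$ and write $S^1=\mathbb R/\mathbb Z$. By the Morse–Bott lemma, we may assume that $P$ is a neighbourhood of the zero section in a Euclidean bundle $\nu\to M$ and that $K(v)=|v|^2/2$. Thus $T_xP=T_xM\oplus\nu_x$. We write $\zeta^\nu$ for the second component of $\zeta\in T_xP$.

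Define $\Pi:\nu_x\to T_xP$ by $\omega(\zeta,\Pi w)=\langle w,\zeta^\nu\rangle$, and put $Jw=(\Pi w)^\nu$. The map $\Pi$ is an isomorphism onto $(T_xM)^\omega$, and $\langle w_1,Jw_2\rangle=\omega(\Pi w_2,\Pi w_1)$. So $J$ is skew-symmetric of rank $2r(x)$. The linearization of $X_K$ at $x$ is $\zeta\mapsto\Pi\zeta^\nu$, which has the same nonzero eigenvalues as $J$. Hence
$$A=J/(2\pi i)$$
is a Hermitian endomorphism of $E=\nu\otimes\mathbb C$. Its positive eigenvalues are the nonzero $a_j(x)$, and $\|A(x)\|=a_1(x)$.

For $L\in\mathbb N$ let $V=E^{\oplus L}$. Identify $y=(y_1,\dots,y_L)\in V_x$ isometrically with the loop
$$t\mapsto\sqrt2\,\operatorname{Re}\sum_l y_le^{2\pi ilt}$$
in $L^2(S^1,\nu_x)$. Time translation acts on $y_l$ with weight $l$. On the unit sphere bundle $SV$ define
$$R(x,y)=\sum_{l=1}^L\frac{\langle A(x)y_l,y_l\rangle}{l}.$$

**Proposition 1.** *Fix $T_*>0$ and $L\ge T_*\max a_1$. For small $\varepsilon\ge0$ there are $S^1$-invariant smooth functions $F_\varepsilon$ on a neighbourhood of $\Omega=\{R\ge1/T_*\}\subset SV$, depending smoothly on $\varepsilon$, with $F_0=1/R$ and with the following property.*

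*For $\varepsilon>0$ there is an injective equivariant map from the critical points $(x,y)$ of $F_\varepsilon$ to the solutions $(\gamma,T)$ of*
$$\gamma:S^1\to P,\qquad \dot\gamma=TX_K(\gamma),\qquad K(\gamma)=\varepsilon^2/2. \tag{1}$$
*Uniformly on $\Omega$, one has $T=F_\varepsilon(x,y)+O(\varepsilon)$, and $\gamma$ lies within $O(\varepsilon)$ of $x$. If $(\gamma,T)$ is nondegenerate, the corresponding critical circle is nondegenerate.*

*Proof.* **Small loops.** Choose a metric on $M$ and a metric connection on $\nu$. Let $\varphi_x(\eta,v)$ be the parallel transport of $v\in\nu_x$ along $s\mapsto\exp_x(s\eta)$, $0\le s\le1$. This is a chart of $P$ at $x$, and $K(\varphi_x(\eta,v))=|v|^2/2$.

Let $\mathcal X_x$ be the space of $H^1$ loops $\xi=(\eta,v)$ in $T_xP$ with $\int\eta=0$. The map $\Psi(x,\xi)=\varphi_x\circ\xi$ is injective on the zero section of $\mathcal X\to M$. Its derivative there is $(\delta x,\delta\xi)\mapsto\delta x+\delta\xi$, an isomorphism onto $H^1(S^1,T_xP)$. Since $M$ is compact, $\Psi$ is an equivariant diffeomorphism from a uniform neighbourhood of the zero section onto an open subset of $H^1(S^1,P)$.

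Put
$$\mathcal A_\varepsilon(x,\xi)=\int_0^1\!\!\int_0^1 s\,(\varphi_x^*\omega)_{s\varepsilon\xi(t)}\big(\xi(t),\dot\xi(t)\big)\,ds\,dt .$$
This is smooth through $\varepsilon=0$, and $\mathcal A_0=\frac12\int\omega_x(\xi,\dot\xi)$. For $\varepsilon>0$, the number $\varepsilon^2\mathcal A_\varepsilon$ is the symplectic area of the small disc bounded by $\gamma=\Psi(x,\varepsilon\xi)$. For $0\ne w\in L^2(S^1,\nu_x)$ define, using $L^2$ products,
$$\Phi_\varepsilon(x,\xi,w)=\mathcal A_\varepsilon(x,\xi)-\langle w,v\rangle+\|w\|.$$

The equation $\partial_w\Phi_\varepsilon=0$ says that $w=Tv$ and $\|v\|=1$, where $T=\|w\|$. After this substitution, the critical point equations of $\Phi_\varepsilon$ become those of
$$\mathcal A_\varepsilon-\tfrac T2(\|v\|^2-1)=\varepsilon^{-2}\Big(\operatorname{area}(\gamma)-T\int\big(K(\gamma)-\varepsilon^2/2\big)\Big).$$
Since $\Psi$ is a diffeomorphism and energy is conserved, these are exactly the equations (1). The same substitution identifies the kernel of the Hessian of $\Phi_\varepsilon$ with the solutions of the linearization of (1). For a nondegenerate orbit that space is spanned by $(\dot\gamma,0)$.

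**Elimination.** Write $w=\rho y+w'$ with $y\in SV_x$, $\rho>0$ and $w'\in V_x^\perp$. For fixed $(x,y)$, the critical point equations in $(\xi,\rho,w')$ are
$$\int(\varphi_x^*\omega)_{\varepsilon\xi}(\zeta,\dot\xi)=\langle w,\zeta^\nu\rangle\quad(\zeta\in\mathcal X_x),\qquad \langle y,v\rangle=\frac{\rho}{\|w\|},\qquad v^\perp=\frac{w'}{\|w\|}, \tag{2}$$
where $v^\perp$ is the projection of $v$ to $V_x^\perp$. They define a smooth map from an open subset of $\mathcal X_x\times\mathbb R\times V_x^\perp$ to $\overline{\mathcal X}_x\times\mathbb R\times V_x^\perp$, where $\overline{\mathcal X}_x$ is the $L^2$-closure.

Let $B=J\partial_t^{-1}$ on loops of mean zero. It acts on the $l$-th Fourier mode as $A/l$, so $R=\langle By,y\rangle$. At $\varepsilon=0$ the first equation in (2) says that $\int w=0$ and $\dot\xi=\Pi w$. Thus $v-\int v=Bw$. A solution of (2) is given by $\rho=1/R$, $w'=0$ and $\int v=0$, and there $\Phi_0=1/(2R)$.

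The linearization of (2) at this solution is invertible, because the inhomogeneous linear system can be solved in the following order.

* The first equation determines the mean of $\delta w'$. It also expresses the mean-zero part of $\delta\xi$, in $H^1$, in terms of $\delta w$.
* The second then determines $\delta\rho$, whose coefficient is $R>0$.
* On modes $|l|>L$, the third determines $\delta w'$ through the operator $R-B$. This is invertible because $R>\max a_1/(L+1)$.
* On constants, the third determines the mean of $\delta v$.

The implicit function theorem and compactness of $\Omega$ give a locally unique solution of (2), smooth in $(\varepsilon,x,y)$. It is equivariant by uniqueness. Let $F_\varepsilon$ be the value of $2\Phi_\varepsilon$ on it.

A critical point of $F_\varepsilon$ gives a critical point of $\Phi_\varepsilon$ with the same nullity, hence a solution of (1), with $T=\|w\|=1/R+O(\varepsilon)$. This solution determines $(x,\xi)$, then $w=Tv$, then $y$. So the map is injective. ∎

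Suppose $(x,y)$ is a critical point of $F_0$ with value $T$. Along the fibre of $SV$ its Hessian is $2T^2(T^{-1}-B)$. The numbers of pairs $(j,l)$ with $l<Ta_j(x)$, and with $l\le Ta_j(x)$, both lie in $[Th(x)-r,Th(x)]$. The fibre has codimension $m$, so
$$2Th(x)-2r\ \le\ \text{index}\ \le\ \text{index}+\text{nullity}\ \le\ 2Th(x)+m. \tag{3}$$
The same bounds hold at nearby critical points of $C^2$-close functions.

Below, $T_*$ and $L$ are always taken large enough for the periods under discussion. Only afterwards is $\varepsilon$ taken small.

## 3. The limiting problem

We use Čech cohomology. For compact pairs, $H^*(X,Y)=H_c^*(X\setminus Y)$, and cohomology is continuous under decreasing intersections.

Let $E^{\ge s}(x)$ be the sum of the eigenspaces of $A(x)$ with eigenvalue at least $s$. For a vector of thresholds $s\in(0,\infty)^d$, define compact subsets of the unit sphere bundle of $E^{\oplus d}$:
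$$S(s)=\{y_l\in E^{\ge s_l}(x)\text{ for all }l\}\ \subset\ \{q_s\ge0\},\qquad q_s=\sum_l\langle(A-s_l)y_l,y_l\rangle .$$
Over each point of $M$ this inclusion is a homotopy equivalence, obtained by shrinking the negative spectral component of $y$. By the Leray spectral sequence it induces an isomorphism in cohomology.

Inequalities between vectors are coordinatewise. If $s'\le s$, then $S(s')\supset S(s)$. Call $s$ *regular* if $0$ is a regular value of $q_s$ on the sphere bundle. With $\mathbf 1=(1,\dots,1)$ we have $q_{s+c\mathbf 1}=q_s-c$. Hence $s+c\mathbf 1$ is regular for almost every $c$. If $s$ is regular, the inclusions between $S(s)$ and $S(s\pm c\mathbf 1)$ are cohomology isomorphisms for small $c$.

Put
$$S_T=S(1/T,2/T,\dots,L/T).$$
This set does not depend on $L$ once $L$ is large. As above, $S_T\subset\{F_0\le T\}$ is a cohomology isomorphism, and therefore also an isomorphism in equivariant cohomology. For regular values $T<T'$ of $F_0$ and small $\varepsilon$, the sublevel pairs of $F_\varepsilon$ and $F_0$ are equivariantly isotopic in $SV$. Consequently
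$$H^*(\{F_\varepsilon\le T'\},\{F_\varepsilon\le T\})\cong H^*(S_{T'},S_T). \tag{4}$$
This holds over any field. It also holds equivariantly, as modules over $H^*_{S^1}(SV)$.

In Sections 3–6 we make the following assumption.

> **(H)** There are an integer $N$ and a sequence $\varepsilon_n\to0^+$ such that $\{K=\varepsilon_n^2/2\}$ carries at most $N$ orbits of minimal period at most $n$.

We shall prove lower bounds for $N$. Minimal periods are bounded away from zero by Yorke's estimate [Yo]. Pass to a subsequence, discard the orbits whose periods tend to infinity, and decrease $N$ accordingly. We are left with orbits $\gamma_n^1,\dots,\gamma_n^N$. Their minimal periods converge to numbers $\tau_1,\dots,\tau_N>0$, and their images converge to points $x_1,\dots,x_N\in M$. Put
$$\Sigma=\{k\tau_i: k\ge1,\ 1\le i\le N\}.$$

For fixed $T_*$ and large $n$, every critical circle of $F_{\varepsilon_n}$ corresponds to an iterate of some $\gamma_n^i$. Each iterate accounts for at most one circle. As $n\to\infty$, circles belonging to the $k$-th iterate of $\gamma_n^i$ accumulate only at critical points of $F_0$ that lie over $x_i$ and have value $k\tau_i$.

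It follows from (4) that, over any field $\mathbb F$,
$$H^*(S_{T'},S_T;\mathbb F)=0\qquad\text{if }[T,T']\cap\Sigma=\varnothing. \tag{5}$$
For non-regular endpoints, approximate from above and use continuity. Since $S_T$ is empty for small $T$ and nonempty for large $T$, we get $\Sigma\ne\varnothing$. This already proves the existence of one orbit on every low level.

By (5), the space
$$\mathcal L(T;\mathbb F)=H^*(S_{T+\delta},S_{T-\delta};\mathbb F)$$
is independent of small $\delta>0$, and it vanishes for $T\notin\Sigma$. It is the cohomology of a pair of compact manifolds that does not depend on $\mathbb F$. Thus $\dim\mathcal L(T;\mathbb Q)\le\dim\mathcal L(T;\mathbb F_p)$, and for fixed $T$ the right side is bounded independently of $p$.

## 4. An upper bound for local cohomology

Sárközy's theorem [Sá] states that a set of positive integers of positive upper density contains two elements whose difference is $p-1$ for a prime $p$. We need the following consequence. *Given finitely many real numbers $\theta_k$ and $\eta>0$, there are arbitrarily large primes $p$ such that every $(p-1)\theta_k$ is within $\eta$ of an integer.*

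To see this, partition the multiples $n$ of a large integer according to which of finitely many small cubes of the torus contains $(n\theta_k)_k$. Then apply the theorem to a class of positive upper density.

**Proposition 2.** *For every $\sigma\in\Sigma$, $\ \liminf_{k\to\infty}\dim\mathcal L(k\sigma;\mathbb Q)<\infty$.*

*Proof.* Choose a common multiple $T$ of $\sigma$ and of all $\tau_i$ commensurable with $\sigma$. Take it so large that the intervals
$$[\,2Tc-2r,\ 2Tc+m\,],\qquad c\in\{h(x_1),\dots,h(x_N)\}, \tag{6}$$
are more than $1$ apart for distinct $c$.

Choose $0<\eta<1/(2r)$ smaller than the distance to $\mathbb Z$ of every non-integer $Ta_j(x_i)$. Let $p$ be any of the infinitely many odd primes for which every $(p-1)Ta_j(x_i)$ is within $\eta$ of an integer. It suffices to prove
$$\dim\mathcal L(pT;\mathbb F_p)=\dim\mathcal L(T;\mathbb F_p). \tag{7}$$

Let $G=\mathbb Z/p\subset S^1$. The fixed set $SV^G$ consists of the modes divisible by $p$. After relabelling these modes, $F_0$ restricts there to $pF_0$. Take $\delta$ small with $pT\pm\delta$ regular for $F_0$, take $n$ large, and let $W_\pm=\{F_{\varepsilon_n}\le pT\pm\delta\}$. By the equivariant isotopy behind (4), the pair $(W_+,W_-)$ computes $\mathcal L(pT)$ and its fixed pair computes $\mathcal L(T)$.

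**Critical points.** A critical circle in this window is a $k$-th iterate with $k\tau_i=pT$. Then $\tau_i$ is commensurable with $\sigma$, so $T/\tau_i\in\mathbb Z$ and $p\mid k$. Since the map in Proposition 1 is injective and equivariant, the circle lies in $SV^G$.

At a limiting critical point over $x_i$, the Hessian normal to $SV^G$ is a positive multiple of $\bigoplus_{p\nmid l}\big((pT)^{-1}-A/l\big)$. If $Ta_j(x_i)$ is an integer, then $pTa_j(x_i)$ is divisible by $p$. Otherwise $pTa_j(x_i)$ is not an integer, by the choice of $\eta$. So the normal Hessian is nondegenerate. Its index is $2\kappa$, where
$$\kappa=\sum_j\big(\lceil pTa_j(x_i)\rceil-\lceil Ta_j(x_i)\rceil\big).$$
Each summand is within $\eta$ of $(p-1)Ta_j(x_i)$. Hence $\kappa$ is the integer nearest to $(p-1)Th(x_i)$. In particular $\kappa=\kappa_c$ depends only on $c=h(x_i)$.

Perturb $F_{\varepsilon_n}$ slightly and $G$-invariantly near its critical circles, so that its restriction to $SV^G$ becomes Morse in the window. By normal nondegeneracy, all new critical points lie in $SV^G$ and are nondegenerate. For each of them there is a value $c$ such that its index in $SV^G$ lies in the interval (6) and its normal index is $2\kappa_c$.

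**Localization.** Use coefficients $\mathbb F_p$. Let $\Lambda=H^*(BG)$, a free module of rank two over $\mathbb F_p[u]$, where $\deg u=2$. Filter by the critical levels of the perturbed function. This gives spectral sequences $\mathcal E_k$ converging to $H_G^*(W_+,W_-)$ and $\mathcal E'_k$ converging to $H^*(W_+^G,W_-^G)$. Restriction to the fixed set gives a morphism $\mathcal E_k\to\mathcal E'_k\otimes\Lambda$.

Since the intervals (6) are more than $1$ apart, $\mathcal E'_k$ splits by degree as a sum of spectral sequences $\mathcal E'_k(c)$. At each critical point, restriction multiplies the Thom class by the Euler class of the negative normal space. This Euler class is a nonzero multiple of $u^{\kappa_c}$. So for $k=1$ restriction is an isomorphism
$$\mathcal E_k\ \xrightarrow{\ \cong\ }\ \bigoplus_c\mathcal E'_k(c)\otimes u^{\kappa_c}\Lambda .$$
The differentials on the right act only on the first factors. Taking cohomology, the isomorphism persists for every $k$. Therefore $H_G^*(W_+,W_-)$ is free over $\mathbb F_p[u]$, of rank $2\dim\mathcal L(T;\mathbb F_p)$.

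By the Gysin sequence with Euler class $u$, this rank equals the total Betti number of $(W_+,W_-)\times_GS^1$. The $G$-action on $(W_+,W_-)$ extends to $S^1$, so this pair is homeomorphic to $(W_+,W_-)\times(S^1/G)$. Its total Betti number is therefore $2\dim\mathcal L(pT;\mathbb F_p)$. This proves (7). ∎

## 5. Rigidity of the limiting problem

Let $\ell=(\ell_1,\dots,\ell_d)$ be a vector of distinct positive integers. Say that $\ell$ *jumps at $T$* if
$$H^*\big(S(\ell/(T+\delta)),\,S(\ell/(T-\delta))\big)\ne0\quad\text{for all small }\delta>0 .$$
Note that $S(\ell/T)$ is the part of $S_T$ supported on the modes $\ell_1,\dots,\ell_d$.

We use Borel's inequality [Br, Ch. III, §10]. For a circle action with finitely many orbit types on a compact finite-dimensional pair, the total rational Betti number of the fixed pair is at most that of the pair.

**Lemma 3.** *If $q$ vectors with pairwise disjoint sets of entries jump at $T$, then $q\le r(m+1)\dim\mathcal L(T;\mathbb Q)$. In particular, jumps occur only at points of $\Sigma$.*

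*Proof.* Take $\delta$ small, and let $P_\pm$ be the quotient of $S_{T\pm\delta}$ by scalar multiplication. Let $u$ be the Euler class of this free circle action.

Each fibre of $P_+\setminus P_-\to M$ has the form $\mathbb{CP}^{k+j-1}\setminus\mathbb{CP}^{k-1}$ with $0\le j\le r$. Its compactly supported cohomology is killed by $u^r$. The Leray filtration has at most $m+1$ steps, so $u^{r(m+1)}$ kills $H^*(P_+,P_-)$. By the Gysin sequence, the cokernel of $u$ embeds in $\mathcal L(T;\mathbb Q)$. Hence
$$\dim H^*(P_+,P_-)\le r(m+1)\dim\mathcal L(T;\mathbb Q).$$

Now let another circle act with weight $i$ on the modes listed in the $i$-th vector, for $1\le i\le q$, and with weight $0$ on all other modes. It preserves $(P_+,P_-)$. The fixed pair contains the projectivizations of the $q$ jumping pairs as disjoint open and closed pieces. Each has nonzero cohomology, again by the Gysin sequence. Borel's inequality gives $q\le\dim H^*(P_+,P_-)$. ∎

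The set $\Delta_0=\{1/\sigma:\sigma\in\Sigma\}$ is bounded above, and $0$ is its only accumulation point. The next statement is the key step.

**Proposition 4.** *Let $d\ge1$ and $s'\le s$ in $(0,\infty)^d$. If no interval $[s'_l,s_l]$ meets $\Delta_0$, then $H^*(S(s'),S(s))=0$.*

*Proof.* By approximation from below and continuity, we may assume that $s'$ and $s$ are regular and that $s'_l<s_l$ for all $l$. Suppose that $0\ne\alpha\in H^*(S(s'),S(s))$.

**Step 1: a homogeneous function.** Let $Q$ be the box $\prod_l[s'_l,s_l]$, and put
$$D=\{t\in Q:\ \alpha\text{ restricts nontrivially to }(S(t),S(s))\}.$$
This set is downward closed in $Q$. By regularity, for small $c>0$ it contains $s'+c\mathbf 1$ and does not contain $s-c\mathbf 1$. For $\ell\in(0,\infty)^d$ define
$$\theta(\ell)=\inf\{T>0:\ \ell/T\le t\text{ for some }t\in D\}.$$
The function $\theta$ is positive, monotone and homogeneous of degree one. It is therefore locally Lipschitz. Moreover $\theta(s')<1<\theta(s)$, so $\theta=1$ somewhere in the interior of $Q$. Thus
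$$\Gamma=\{\ell:\ \ell/\theta(\ell)\in\operatorname{int}Q,\ \text{the entries of $\ell$ are distinct}\}$$
is a nonempty open cone.

Let $\ell\in\Gamma\cap\mathbb Z^d$ and $T=\theta(\ell)$. For small $\delta$ we have $\ell/(T+\delta)\in D$ and $\ell/(T-\delta)\in Q\setminus D$. By the exact sequence of a triple, $\ell$ jumps at $\theta(\ell)$. Lemma 3 gives
$$\theta(\Gamma\cap\mathbb Z^d)\subset\Sigma. \tag{8}$$

**Step 2: $\theta$ is linear on an open cone.** By Rademacher's theorem, $\theta$ is differentiable at almost every $t\in\Gamma$. Fix such a point and put $\lambda=d\theta(t)$, so that $\lambda(t)=\theta(t)$. Choose $\ell^{(k)}\in\mathbb Z^d$ at bounded distance from $kt$. Homogeneity and differentiability give
$$\theta(\ell^{(k)}+v)-\theta(\ell^{(k)})\longrightarrow\lambda(v)\qquad(k\to\infty)$$
for every fixed $v\in\mathbb Z^d$.

By (8), for large $k$ two of the $N+1$ numbers $\theta(\ell^{(k)}+jv)$, $0\le j\le N$, lie in the same group $\tau_i\mathbb Z$. Passing to a subsequence and taking the limit, we find
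$$\lambda(v)\in\Theta:=\bigcup_i(\tau_i/N!)\,\mathbb Z .$$
The set $\Theta$ is closed and discrete. So the group $\lambda(\mathbb Z^d)$ is cyclic, and $\lambda=\sigma_0\langle\mathbf n,\cdot\rangle$ for some $\sigma_0>0$ and some primitive $\mathbf n\in\mathbb Z^d$.

On a small closed ball in $\Gamma$, the differentials of $\theta$ are bounded and have entries in $\Theta$. Hence only finitely many of them occur. The corresponding closed sets $\{\theta=\lambda\}$ cover almost all of the ball, and so all of it. One of them has interior. Therefore $\theta=\sigma_0\langle\mathbf n,\cdot\rangle$ on a nonempty open cone $\Gamma'\subset\Gamma$.

**Step 3: $\mathbf n$ cannot have just one nonzero entry.** In that case $\theta(\ell)=\sigma_0\ell_l$ on $\Gamma'$ for some $l$. Every large integer occurs as the $l$-th entry of a lattice point of $\Gamma'$. By (8) there are distinct primes $p,p'$ and an index $i$ with $p\sigma_0,\,p'\sigma_0\in\tau_i\mathbb Z$. Thus $\sigma_0\in\Sigma$. But $1/\sigma_0=\ell_l/\theta(\ell)$ lies in $[s'_l,s_l]$, contrary to the hypothesis.

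**Step 4: $\mathbf n$ cannot have two or more nonzero entries.** In that case there is $v\in\mathbb Z^d$ orthogonal to $\mathbf n$ with all entries nonzero. Fix $\ell\in\Gamma'\cap\mathbb Z^d$ and put $\sigma=\theta(\ell)\in\Sigma$. For a small constant $c>0$ and every $k\ge1$, the integer vectors
$$k\ell+jv,\qquad 0\le j\le ck,$$
lie in $\Gamma'$, and so they all jump at $k\sigma$. Their sets of entries are pairwise disjoint if $c\max|v_l|<1/2$. By Lemma 3,
$$\dim\mathcal L(k\sigma;\mathbb Q)\ge \frac{ck}{r(m+1)}\qquad\text{for all }k.$$
This contradicts Proposition 2. ∎

## 6. Counting orbits

Let $\Delta$ be the union of $\Delta_0$ with any finite subset of $(0,\infty)$. Call the components of $(0,\infty)\setminus\Delta$ *chambers*. In each chamber $I$ choose a *marker* $\mu_I\in I$, with $\mu_I>\max a_1$ for the unbounded chamber. For $s\in I$ put $\mu(s)=\mu_I$.

For $0<a\le\max a_1$, let $\bar a\in\Delta$ be the upper endpoint of the highest chamber whose marker is at most $a$. Put $\bar0=0$. Then
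$$\mu(s)\le a\iff s<\bar a\qquad(s\notin\Delta). \tag{9}$$
The map $a\mapsto\bar a$ is nondecreasing and right-continuous. So the rounded frequencies $\bar a_j$ and their sum
$$\bar h=\bar a_1+\dots+\bar a_r$$
are upper semicontinuous on $M$. If $a_j(x)>0$, then $\bar a_j\le\bar a_j(x)$ near $x$, because $\Delta$ is discrete.

Fix a bounded chamber $I_*$ and let $C=\{a_r\ge\mu_{I_*}\}$, a compact subset of $M^\circ$. On $C$ the function $\bar h$ takes finitely many values $t_1>t_2>\cdots$. Put
$$C_i=C\cap\{\bar h=t_i\},\qquad \mathcal I=\{i:H_c^*(C_i)\ne0\}.$$
For $i\in\mathcal I$, let $c_i$ be the largest number of positive-degree classes of $H^*(M)$ whose product acts nontrivially on $H_c^*(C_i)$.

**Proposition 5.** *For all choices of $\Delta$, markers and $I_*$:*

1. *$N\ge\sum_{i\in\mathcal I}(r+c_i)$.*
2. *For $i\in\mathcal I$, the number $t_i$ is one of $h(x_1),\dots,h(x_N)$.*
3. *Suppose that for each $n$ all orbits of period at most $n$ on the $n$-th level, iterates included, are nondegenerate. Then $N\ge r\sum_i\dim H_c^*(C_i)$.*

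*Proof.* **The window.** Fix $\delta_0>0$ with $4\delta_0\max\Delta<1$. By Dirichlet's theorem there are arbitrarily large $T$ such that $\operatorname{dist}(Tz,\mathbb Z)<\delta_0z$ for each of the finitely many $z\in\Delta$ above $\mu_{I_*}$. Take such a $T$; it will be required to exceed finitely many constants below.

Choose $\delta\in(\delta_0,2\delta_0)$ so that $T_\pm=T\pm\delta$ are regular values of $F_0$ and no $l/T_\pm$ lies in $\Delta$. Then
$$\lfloor T_+z\rfloor-\lfloor T_-z\rfloor=1\qquad(z\in\Delta,\ z>\mu_{I_*}). \tag{10}$$
Also $2\delta<\min\tau_i$. So for large $n$ each orbit $\gamma_n^i$ contributes at most one critical circle of $F=F_{\varepsilon_n}$ with value in $[T_-,T_+]$. Put
$$\mathcal H=H^*_{S^1}(\{F\le T_+\},\{F\le T_-\}).$$
This is a module over $H^*(M)[u]$, where $u$ now generates $H^2(BS^1)$. All stabilizers are finite, so rational equivariant cohomology is the cohomology of the quotient.

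**Rounding.** Let $s^\pm=(l/T_\pm)_{l\le L}$, with $L>T_+\max\Delta$, and put $\bar S_\pm=S(\mu(s^\pm))$. The pairs $(S_{T_+},S_{T_-})$ and $(\bar S_+,\bar S_-)$ both include into the pair with thresholds $\min(s^\pm,\mu(s^\pm))$. By Proposition 4 these inclusions are cohomology isomorphisms, and hence also isomorphisms in equivariant cohomology. Together with (4) this gives a module isomorphism
$$\mathcal H\cong H_c^*\big((\bar S_+\setminus\bar S_-)/S^1\big).$$

By (9), the fibre of $\bar S_\pm$ over $x$ is the unit sphere in a complex vector space $W_\pm(x)$ of dimension
$$n_\pm(x)=\sum_j\lfloor T_\pm\bar a_j(x)\rfloor,\qquad |n_\pm(x)-T\bar h(x)|\le2r .$$

For locally closed $U\subset M$, let $\mathcal H(U)$ be the compactly supported cohomology of the part of $(\bar S_+\setminus\bar S_-)/S^1$ over $U$. The fibre over $x$ is a difference of weighted projective spaces, with compactly supported cohomology in degrees $2n_-(x),\dots,2n_+(x)-2$. Put $D_0=4r+m$. The Leray spectral sequence shows that
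$$\mathcal H^q(U)=0\quad\text{unless}\quad 2T\inf_U\bar h-D_0\le q\le2T\sup_U\bar h+D_0. \tag{11}$$

**Separating the strata.** Choose $\eta>0$, independent of $T$, smaller than the length of $I_*$ and than all gaps between the $t_i$. Let $U_i=\{t_i-\eta\le\bar h<t_i+\eta\}$. The set $\{\bar h<t_i+\eta\}$ is open, and $U_i$ is closed in it. By (11) and the long exact sequences, the module maps
$$\mathcal H\longleftarrow\mathcal H(\{\bar h<t_i+\eta\})\longrightarrow\mathcal H(U_i)$$
are isomorphisms in the degrees
$$|q-2Tt_i|\le D_0, \tag{12}$$
once $T$ is large. These degree ranges are then disjoint for different $i$.

The set $C_i=C\cap U_i$ is closed in $U_i$. It is also open in $U_i$. Indeed, let $x'\notin C$ be close to $x\in C_i$. Then $\bar a_j(x')\le\bar a_j(x)$ for all $j$, and
$$\bar a_r(x')\le\inf I_*<\sup I_*\le\bar a_r(x).$$
So $\bar h(x')<t_i-\eta$. It follows that $\mathcal H(C_i)$ is a direct summand of the module $\mathcal H(U_i)$. By (11) it lives entirely in the degrees (12).

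**The cohomology of a stratum.** On $C_i$ each $\bar a_j$ is locally at most its value at a given point, and their sum is constant. So each is locally constant. Therefore $W_-\subset W_+$ are $S^1$-vector bundles over $C_i$. By (10), the orthogonal complement $W'$ of $W_-$ in $W_+$ has rank $r$.

The space $SW_+\setminus SW_-$ is equivariantly homeomorphic to the pullback of $W_-$ to $SW'$. The Thom isomorphism, followed by the Leray–Hirsch theorem for $SW'/S^1\to C_i$, gives
$$\mathcal H(C_i)\cong\bigoplus_{k=0}^{r-1}u^k\,H_c^*(C_i) \tag{13}$$
as ungraded $H^*(M)$-modules. Multiplication by $u$ carries each summand except the last isomorphically onto the next.

Thus for $i\in\mathcal I$ there are a homogeneous $g\in\mathcal H$ and positive-degree classes $\beta_1,\dots,\beta_{r-1+c_i}\in H^*(M)[u]$ such that
$$g,\quad\beta_1g,\quad\beta_2\beta_1g,\quad\dots,\quad\beta_{r-1+c_i}\cdots\beta_1g \tag{14}$$
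are all nonzero and have degrees in the range (12).

**Lusternik–Schnirelmann theory.** The critical circles of $F$ in the window are isolated. The change in equivariant cohomology across a critical level is the direct sum of the local equivariant cohomologies of the circles on it. We use three standard facts about these groups.

* Positive-degree classes act trivially, because a tubular neighbourhood of a circle has the rational equivariant cohomology of a point.
* They lie in degrees between the index and the index plus nullity, by the splitting lemma [GM] on a slice.
* They have dimension at most one when the circle is nondegenerate.

By (3), the local cohomology of the circle belonging to $\gamma_n^j$ lies in degrees within $D_1$ of $2Th(x_j)$, where $D_1=2r+m+4\delta_0\max h$.

For homogeneous $0\ne g\in\mathcal H$, let $\operatorname{lev}(g)$ be the lowest critical value such that $g$ restricts nontrivially to the sublevel pair just above it. This restriction comes from local cohomology at that level, in degree $\deg g$. Hence $\operatorname{lev}(\beta g)>\operatorname{lev}(g)$ whenever $\deg\beta>0$ and $\beta g\ne0$.

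The chain (14) therefore yields $r+c_i$ distinct critical circles, and so $r+c_i$ distinct orbits $\gamma_n^j$. Each satisfies
$$2T\,|h(x_j)-t_i|\le D_0+D_1 .$$
The finitely many numbers $h(x_j)$ and $t_i$ do not depend on $T$. For large $T$ this inequality forces $h(x_j)=t_i$, which proves (2). It also shows that different $i$ give different orbits, which proves (1).

In the nondegenerate case $N\ge\dim\mathcal H\ge\sum_i\dim\mathcal H(C_i)$. Now (13) gives (3). ∎

## 7. Proofs of the theorems

**Proof of Theorem A.** If part (1) fails, then (H) holds with $N<r+\mathrm{CL}(M;M^\circ)$. If part (2) fails, then (H) holds with $N<rb$, together with the hypothesis of Proposition 5(3). We exclude both possibilities.

Take $\Delta=\Delta_0$ and any markers. As $I_*$ approaches $0$, the interiors of the sets $C$ exhaust $M^\circ$. Every nonzero rational class is detected on a compact cycle. So for suitable $I_*$ we have $\dim H^*(C)\ge b$, and some product of $\mathrm{CL}(M;M^\circ)$ positive-degree classes of $H^*(M)$ is nonzero on $C$.

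Consider the closed filtration $C_1\subset C_1\cup C_2\subset\dots\subset C$. Its exact sequences give
$$\dim H^*(C)\le\sum_i\dim H_c^*(C_i).$$
They also show that every product of $\sum_{i\in\mathcal I}(c_i+1)$ positive-degree classes of $H^*(M)$ annihilates $H^*(C)$. Thus $\mathcal I\neq\varnothing$ and $\sum_{i\in\mathcal I}(c_i+1)\ge\mathrm{CL}(M;M^\circ)+1$. Proposition 5(1) gives
$$N\ \ge\ \mathrm{CL}(M;M^\circ)+1+(r-1)|\mathcal I|\ \ge\ \mathrm{CL}(M;M^\circ)+r .$$
In the nondegenerate case Proposition 5(3) gives $N\ge rb$. Both are contradictions. ∎

Corollaries B and C are special cases of Theorem A.

**Proof of Theorem D.** Now $\min a_r>0$, and we always take $I_*$ so low that $C=M$.

(1) Suppose that (H) holds with $N<r(\mathrm{CL}(M)+1)$. Choose positive-degree classes with $\alpha_1\cdots\alpha_c\ne0$, where $c=\mathrm{CL}(M)$. For a bounded upper semicontinuous function $f$ on $M$ and $0\le k\le c$, put
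$$\lambda_k(f)=\sup\{t:\ \alpha_1\cdots\alpha_k\text{ is nonzero on }\{f\ge t\}\}.$$
Since $h$ has finitely many critical points, the classical Lusternik–Schnirelmann theorem shows that the $c+1$ numbers $\lambda_k(h)$ are distinct.

By adding finitely many points to $\Delta$, we can make $\sup|\bar h-h|$ as small as we like. Then the numbers $\lambda_k(\bar h)$ are also distinct. Each is a value $t_i$ for which $H^*(\{\bar h\ge t_i\})\to H^*(\{\bar h>t_i\})$ is not injective, so that $i\in\mathcal I$. Hence $|\mathcal I|\ge c+1$. Proposition 5(1) gives $N\ge r(c+1)$, a contradiction.

(2) If the number of orbits does not tend to infinity, then (H) holds for some $N$. Let $x_0$ be a global maximum point of $h$ that is not a local maximum of $a_k$. Add to $\Delta$ all the numbers $a_j(x_0)$ and one number above $\max a_1$. Choose $x'$ very close to $x_0$ with $a_k(x')>a_k(x_0)$.

In each bounded chamber, choose the marker below every $a_j(x')$ lying in that chamber. Then $\bar a_j(x')$ is the least element of $\Delta$ that is at least $a_j(x')$. Since $x'$ is close to $x_0$, we get $\bar a_j(x')\ge a_j(x_0)$ for all $j$, with strict inequality for $j=k$. Thus
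$$t_1=\max\bar h>h(x_0)=\max h .$$
The set $C_1$ is compact and nonempty, so $H_c^0(C_1)\ne0$. By Proposition 5(2), $t_1$ is a value of $h$. This is a contradiction. ∎
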